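\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\coh}{\mathsf{coh}}
\DeclareMathOperator{\fmod}{\mathsf{mod}}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\KK}{\Bbbk}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bX}{\mathbb X}
\newcommand{\m}{\mathfrak m}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sK}{\mathsf K}
\newcommand{\sY}{\mathsf Y}
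\newcommand{\ns}{\mathsf s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\ox}{{\vec x}}
\newcommand{\oy}{{\vec y}}
\newcommand{\oc}{{\vec c}}

\title{Noncommutative resolutions smaller than the minimal resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The reconstruction algebra of a rational surface singularity $R$ has one simple module for each exceptional curve, and one more. We show that $R$ can have far smaller noncommutative resolutions. If the dual graph has $\ell$ ends, then $R$ is resolved by an order with at most $11\ell-16$ simple modules, however many curves there are, and linear growth in $\ell$ is unavoidable. In particular, six simple modules suffice for every cyclic quotient surface singularity. For a family of Veronese subrings of weighted projective lines, with arbitrarily many special Cohen--Macaulay modules, we construct a Cohen--Macaulay module with twelve indecomposable summands whose endomorphism ring has finite global dimension. The same method resolves certain Gorenstein threefolds by Cohen--Macaulay modules with about half as many summands as a noncommutative crepant resolution.
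\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Motivation and Overview}
Let $R$ be a complete local rational surface singularity, whose minimal resolution $Y$ has $n$ exceptional curves. Then $R$ has exactly $n+1$ indecomposable special CM modules \cite{Wunram}. The endomorphism ring of their sum is the reconstruction algebra. It has finite global dimension, and it is derived equivalent to $Y$ \cite{VdB,Wemyss}.

Every resolution of $\Spec R$ dominates $Y$, so one expects every noncommutative resolution to contain the reconstruction algebra, at least at the derived level. Ishii--Ueda \cite{IU} embed $\Db(\coh Y)$ into the derived category of the skew group algebra of a quotient singularity. Iyama--Wemyss \cite[Theorem 1.3]{IW} embed it into that of a line bundle over a weighted projective line, and use the comparison to find the special CM modules. Bondal--Orlov \cite[\S5]{BO} and Kuznetsov \cite{K1} predicted minimality statements of this kind in every dimension; see \cite{SV} for further evidence.

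The weakest form of this expectation is numerical: a noncommutative resolution of $R$ should need at least $n+1$ simple modules. The known general lower bound is much smaller, being the number of generators of the Grothendieck group of $R$ (compare \cite{DITV}). This leaves the basic question of how small a noncommutative resolution can be.

We show that the number of curves gives no lower bound at all. Any chain of curves in $Y$, whatever its length and self-intersection numbers, can be resolved using five simple modules.

\subsection{Orders with Few Simple Modules}
Write $\ns(\Lambda)$ for the number of simple modules of a module-finite $R$-algebra $\Lambda$.

\begin{defin}
A \emph{resolving order} of an isolated singularity $R$ is an $R$-subalgebra $\Lambda\subseteq\End_R(M)$ of finite codimension and finite global dimension, where $M=R\oplus M'$ is reflexive and $\Lambda$ contains the projection $e_0$ onto $R$.
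\end{defin}

Such a $\Lambda$ is prime, satisfies $e_0\Lambda e_0=R$, and is Morita equivalent to $R$ over the punctured spectrum. The functor $(-)e_0$ identifies $\Db(\fmod R)$ with a Verdier quotient of $\Db(\fmod\Lambda)$ \cite{Miyachi}, so $\Lambda$ is a categorical desingularization in the sense of \cite{BO}. When $\Lambda=\End_R(M)$ it is a noncommutative resolution in the sense of \cite{DITV}.

A \emph{node} of the dual graph of $Y$ is a vertex with at least three neighbours. Deleting the nodes leaves a disjoint union of \emph{chains}. Let $\ell$ be the number of ends of the graph, with $\ell=2$ if there is only one vertex. Our main result is the following.

\begin{thm}[=\ref{main}]\label{main intro}
Let $R$ be a complete local rational surface singularity, whose dual graph has $\nu$ nodes, $\sigma$ chains and $\ell$ ends. Then $R$ has a resolving order $\Lambda$ with
\[
\ns(\Lambda)\leq 1+\nu+5\sigma\leq 11\ell-16 .
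\]
In particular, every cyclic quotient surface singularity has a resolving order with at most $6$ simple modules, and every quotient surface singularity has one with at most $17$.
\end{thm}

For example, the $A_n$ singularity is resolved with at most six simple modules for every $n$, whereas its crepant resolution has $n+1$. As a function of $\ell$, the bound is optimal up to a constant factor.

\begin{prop}[=\ref{lower}]
If $\Lambda$ is a resolving order of $R$, then $\bZ\oplus\Cl(R)$ is generated by $\ns(\Lambda)$ elements. For each $\ell\geq3$ there is an $R$ with $\ell$ ends for which this forces $\ns(\Lambda)\geq\ell$.
\end{prop}

We do not determine the exact minimum for a given $R$. In particular, we do not know whether it always lies within a constant of the bound given by the class group.

\subsection{Resolutions by CM Modules}
The orders in \ref{main intro} are proper subalgebras of endomorphism rings. This is not the source of the phenomenon, which also occurs for full endomorphism rings of CM modules. Our examples are Veronese subrings $S^{\ox}$ of the coordinate ring $S$ of a weighted projective line, as studied in \cite{IW}.

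\begin{thm}[=\ref{Veronese}]\label{Veronese intro}
Take weights $(p,2,2,2,2,2)$ with $p\geq3$, and let $\ox=b\ox_1+\ox_2+\dots+\ox_6+\beta\oc$, where $0<b<p$ is coprime to $p$ and $\beta\geq3$. Then the completion $R$ of $S^{\ox}$ has a CM module $M=R\oplus M'$, with twelve indecomposable summands up to isomorphism, such that $\End_R(M)$ has finite global dimension.
\end{thm}

When $b=1$, the ring $R$ has $p+6$ indecomposable special CM modules by \cite[Theorem 1.7]{IW}. Similar examples exist among Gorenstein quotient singularities.

\begin{thm}[=\ref{threefold}]\label{threefold intro}
Let $G=\frac1{2q+1}(1,q,q)\leq\mathrm{SL}(3,\KK)$ with $q\geq5$, and let $R=\KK[[x,y,z]]^G$. Then $R$ has a CM module $M=R\oplus M'$, with $q+9$ indecomposable summands up to isomorphism, such that $\End_R(M)$ has finite global dimension.
\end{thm}

Here the skew group algebra, which is derived equivalent to a crepant resolution \cite{BKR}, has $2q+1$ simple modules. As a by-product, the minimality conjecture \cite[Conjecture 5.1]{BO} fails already for reasons of rank, and it fails among endomorphism rings of CM modules; see \ref{no embedding}.

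\subsection{The Method}
We start from a known resolution, add four simple modules, and then remove a long string of the old ones. The first step refines the syzygy construction of Dao--Iyama--Iyengar--Takahashi--Wemyss--Yoshino \cite{Syz}, which we view as a gluing in the sense of Orlov \cite{Orlov}. That construction only ever increases the number of simple modules. The idea of then removing a different piece is suggested by the failure of the Jordan--H\"older property for Bondal's quiver \cite{K2}. The new ingredient is a single algebra $\sE$ with four simple modules, which carries arbitrarily long chains of modules imitating the simple modules of a string. The imitation is not perfect, but its error is nilpotent, and this is enough.

\medskip
\noindent\textbf{Conventions.} The field $\KK$ is algebraically closed of characteristic zero, and $(R,\m)$ is a complete noetherian local $\KK$-algebra with residue field $\KK$. Modules are right modules unless stated otherwise, maps are composed from right to left, and $D=\Hom_\KK(-,\KK)$. The global dimension of a module-finite $R$-algebra is the largest projective dimension of a simple module.

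\section{Adding and Removing Simple Modules}

Throughout this section and the next, $\Lambda$ is a module-finite $R$-algebra of finite global dimension.

\subsection{Adding a Syzygy}

\begin{setup}\label{setup}
Let $\sF$ be a finite dimensional algebra of finite global dimension, and let $V$ be a finite dimensional $\sF$-$\Lambda$-bimodule, faithful over $\sF$, with $V\m=0$. Fix $c\geq1$ such that $\Ext^t_\Lambda(V,\Lambda)=0$ for all $t\leq c$. Let $P_\bullet\to V$ be the minimal projective resolution over $\Lambda$, and set $N:=\Omega^cV\subseteq P_{c-1}$.
\end{setup}

Lifting along $P_\bullet$ identifies $\End_\Lambda(V)$ with the stable endomorphism ring of $N$ \cite[proof of Theorem 1]{Syz}. Thus there is a surjection $\rho\colon\End_\Lambda(N)\to\End_\Lambda(V)$, whose kernel consists of the maps factoring through a projective. Define
\[
\Lambda_V:=\{\phi\in\End_\Lambda(\Lambda\oplus N)\mid \rho(\phi_{NN})\in\sF\}.
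\]
This is an $R$-subalgebra, since $V\m=0$. If $\varepsilon$ is the projection onto $\Lambda$, then $\varepsilon\Lambda_V\varepsilon=\Lambda$ and $\Lambda_V/(\varepsilon)=\sF$. Hence
\begin{equation}\label{count}
\ns(\Lambda_V)=\ns(\Lambda)+\ns(\sF).
\end{equation}

To study $\Lambda_V$, consider the triangular matrix algebra $\Theta:=\left(\begin{smallmatrix}\sF&V\\0&\Lambda\end{smallmatrix}\right)$, which has finite global dimension. Let $f\in\Theta$ be the identity of $\sF$, and regard $\Lambda$-modules as $\Theta$-modules killed by $f$. On derived categories, $j^*:=(-)(1-f)$ has a right adjoint $j_*$, and $i^*:=(-)f$ has as right adjoint the restriction $i_*$ along $\Theta\to\sF$. Their composite is
\[
i^*j_*=\sY:=\RHom_\Lambda(V,-).
\]
Let $P_{<c}$ be the complex $P_{c-1}\to\dots\to P_0$, placed in degrees $0,\dots,c-1$. Append $f\Theta$ in degree $c$, using the map $P_0\to V\subseteq f\Theta$, and call the result $\widetilde N$. There are triangles
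\begin{equation}\label{triangles}
f\Theta[-c]\to\widetilde N\to P_{<c}\to,\qquad\quad N\to\widetilde N\to i_*\sF[-c]\to .
\end{equation}

\begin{prop}\label{tilting}
The complex $\Lambda\oplus\widetilde N$ is a tilting complex over $\Theta$, with endomorphism ring $\Lambda_V$. In particular $\Lambda_V$ has finite global dimension.
\end{prop}
\begin{proof}
Generation follows from the first triangle in \eqref{triangles}, and $\RHom_\Theta(\Lambda,\widetilde N)=j^*\widetilde N=N$.

For a $\Lambda$-module $L$ we have $\RHom_\Theta(\widetilde N,L)=\Hom_\Lambda(P_{<c},L)$. Suppose that $\Ext^t_\Lambda(V,L)=0$ for all $t<c$. Then this complex has cohomology only in degree zero, where it consists of those maps $N\to L$ that extend to $P_{c-1}$. This applies to $L=\Lambda$, and there every map extends since $\Ext^c_\Lambda(V,\Lambda)=0$. By dimension shifting it also applies to $L=N$, and there the maps that extend form $\Ker\rho$.

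Lastly $\RHom_\Theta(\widetilde N,i_*\sF[-c])=\sF$. By the second triangle, $\RHom_\Theta(\widetilde N,\widetilde N)$ is therefore concentrated in degree zero, and there is an exact sequence
\[
0\to\Ker\rho\to\End_\Theta(\widetilde N)\to\sF\to0.
\]
A chain endomorphism of $\widetilde N$ that acts on $f\Theta$ by an element of $\sF$ lifts the action of that element on $V$. So $j^*$ maps $\End_\Theta(\widetilde N)$ isomorphically onto $\rho^{-1}(\sF)$, and hence maps $\End_\Theta(\Lambda\oplus\widetilde N)$ isomorphically onto $\Lambda_V$. The last statement follows from \cite{Rickard}.
\end{proof}

\subsection{Computing Extensions}
Call a finite length $\Lambda$-module $X$ \emph{$V$-exact} if $\Hom_\Lambda(P_\bullet,X)$ has zero differential. Since $P_\bullet$ is minimal, this says that for all $t$ the dimension of $\Ext^t_\Lambda(V,X)$ is the sum of the dimensions of $\Ext^t_\Lambda(V,A)$ over the composition factors $A$ of $X$.

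The map $\Lambda\to\Lambda_V/(1-\varepsilon)$ is surjective. Hence a $\Lambda$-module extends in at most one way to a $\Lambda_V$-module killed by $1-\varepsilon$.

\begin{lemma}\label{les}
Every $V$-exact module extends in this way. If $X$ and $X'$ are $V$-exact, there is a long exact sequence
\[
\dots\to\Ext^t_{\Lambda_V}(X,X')\to\Ext^t_\Lambda(X,X')\xrightarrow{\ \partial\ }\Hom_{\mathrm D(\sF)}(\tau^{<c}\sY X,\tau^{\geq c}\sY X'[t])\to\dots
\]
where $\partial(g)$ is the composite $\tau^{<c}\sY X\to\sY X\xrightarrow{\sY g}\sY X'[t]\to\tau^{\geq c}\sY X'[t]$.
\end{lemma}
\begin{proof}
The truncation map $i^*j_*X=\sY X\to\tau^{\geq c}\sY X$ gives, by adjunction, a triangle
\begin{equation}\label{lift}
\widetilde X\to j_*X\to i_*\tau^{\geq c}\sY X\to
\end{equation}
with $j^*\widetilde X=X$ and $i^*\widetilde X=\tau^{<c}\sY X$. We claim that $H:=\RHom_\Theta(\widetilde N,\widetilde X)$ is zero. By \eqref{lift} and \eqref{triangles} respectively, there are triangles
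\[
H\to\RHom_\Lambda(N,X)\to(\tau^{\geq c}\sY X)[c]\to,\qquad \Hom_\Lambda(P_{<c},X)\to H\to(\tau^{<c}\sY X)[c]\to.
\]
The first shows that $H$ lies in degrees $\geq0$, and the second that it lies in degrees $\leq0$. Since $X$ is $V$-exact, the outer terms of the second triangle have opposite Euler characteristics. Hence $H=0$.

Also $\RHom_\Theta(\Lambda,\widetilde X)=X$. So under \ref{tilting}, the object $\widetilde X$ corresponds to a $\Lambda_V$-module that is killed by $1-\varepsilon$ and restricts to $X$. For the long exact sequence, apply $\Hom(\widetilde X,-)$ to the triangle \eqref{lift} for $X'$, and use the two adjunctions. The map $\widetilde X\to j_*X'[t]$ corresponding to $g$ is $\widetilde X\to j_*X\xrightarrow{j_*g}j_*X'[t]$, and applying $i^*$ gives the formula for $\partial$.
\end{proof}

\subsection{Removing Simple Modules}
The next result will be applied to $A=\Lambda_V$.

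\begin{prop}\label{remove}
Let $A$ be a module-finite $R$-algebra of finite global dimension, and let $C$ be a finite dimensional factor algebra of $A$. Let $S_j$, for $j\in J$, be the simple $C$-modules, with projective covers $X_j$ over $C$. Suppose that $J$ has a total order $\prec$ such that
\[
\RHom_A(X_j,S_j)=\KK\quad\text{and}\quad\RHom_A(X_i,S_j)=0\ \text{ for } i\prec j .
\]
If $e\in A$ is an idempotent that kills exactly the simple modules $S_j$, then $eAe$ has finite global dimension.
\end{prop}
\begin{proof}
The restriction functor $\kappa\colon\Db(\fmod C)\to\Db(\fmod A)$ has right adjoint $\kappa^!=\RHom_A(C,-)$. Let $\mathcal C_j$ be the thick subcategory generated by the $S_i$ with $i\succeq j$. By assumption, if $L=S_i$ with $i\succeq j$, then the unit $L\to\kappa^!\kappa L$ becomes an isomorphism after applying $\RHom_C(X_h,-)$ for any $h\preceq j$. The same then holds for every $L\in\mathcal C_j$. Thus the cone of the unit on $\mathcal C_j$ lies in the subcategory generated by the $S_i$ with $i\succ j$.

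Let $F_0$ be a simple $A$-module, and let $F_{t+1}$ be the cone of $\kappa\kappa^!F_t\to F_t$. Then $F_te\cong F_0e$ for all $t$. By the triangle identity for the adjunction, $\kappa^!F_{t+1}$ is a shift of the cone of the unit on $\kappa^!F_t$. Hence $F:=F_{|J|}$ satisfies $\kappa^!F=0$, and so $\RHom_A(S_j,F)=0$ for all $j\in J$.

Consider the cone $Z$ of the natural map $F\to\RHom_{eAe}(Ae,Fe)$. It is bounded below, its cohomology modules have finite length and are killed by $e$, and $\RHom_A(S_j,Z)=0$ for all $j\in J$. The lowest nonzero cohomology module of $Z$ would contain some $S_j$, so $Z=0$. Thus $\RHom_{eAe}(Ae,F_0e)\cong F$ is bounded.

Every simple $eAe$-module has the form $F_0e$, so $Ae$ has finite projective dimension over $eAe$. Applying $(-)e$ to a finite projective resolution of $F_0$ now shows that $F_0e$ has finite projective dimension.
\end{proof}

\section{Strings}

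\subsection{Definition}
Fix coprime integers $0<a<r$. Let $B$ be the path algebra of $1\to2\to\dots\to r-1$, whose modules we view as representations. Write $A_j$ for the simple modules, with indices read modulo $r$, and $[i,j]$ for the uniserial module with top $A_i$ and socle $A_j$. Set
\[
J:=\{1,\dots,r-1\}\setminus\{a\},\qquad C:=B/(e_a).
\]
The indecomposable projective $C$-modules are $X_i=[i,a-1]$ for $i<a$, and $X_i=[i,r-1]$ for $i>a$. For $i\in J$ and $1\leq j<r$ we have
\begin{equation}\label{B table}
\RHom_B(X_i,A_j)=\begin{cases}\KK&\text{if } j=i,\\ \KK[-1]&\text{if } j=a>i,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

\begin{defin}
A \emph{string} in $\Lambda$ of type $(r,a)$ and degree $d\geq1$ is a surjection $\Lambda\to B$ such that, for every $j\in J$, the cohomology of $\RHom_\Lambda(B,A_j)$ is $A_j$ in degree $0$, is $A_{j-a}$ in degree $d$, and is zero otherwise.
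\end{defin}

Since $a$ is a unit modulo $r$, the set $J$ can be ordered as
\begin{equation}\label{order}
-a\prec-2a\prec\dots\prec-(r-2)a .
\end{equation}
The successor of $j$ is $j-a$, except that the last element satisfies $j-a\equiv a$.

\subsection{An Algebra with Four Simple Modules}
Let $\sK$ be the Kronecker algebra, whose modules are pairs of linear maps $(\alpha,\beta)$ between two vector spaces. Let $\theta$ be the autoequivalence $(\alpha,\beta)\mapsto(\alpha,\beta-\alpha)$. For $t\in\bZ$ let $K_t$ be the module $\KK\rightrightarrows\KK$ with maps $(1,t)$, and let $P$ be the simple projective module. Then
\[
\theta K_t=K_{t-1},\quad\theta P=P,\quad\RHom_\sK(K_t,K_{t'})=0\ \text{ for }t\neq t',\quad\RHom_\sK(K_t,P)=\KK[-1].
\]

Let $\sE$ be the triangular matrix algebra whose modules are quadruples $F=(F^0,F^1,u,v)$, where $F^0,F^1$ are $\sK$-modules and $u\colon F^0\to F^1$ and $v\colon F^0\to\theta F^1$ are $\sK$-linear. It has four simple modules and finite global dimension, and it does not depend on $(r,a)$. For two modules $F$ and $G$, the complex $\RHom_\sE(F,G)$ is the fibre of
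\begin{equation}\label{E complex}
\begin{aligned}
\RHom_\sK(F^0,G^0)\oplus\RHom_\sK(F^1,G^1)&\to\RHom_\sK(F^0,G^1)\oplus\RHom_\sK(F^0,\theta G^1),\\
(f_0,f_1)&\mapsto(f_1u-uf_0,\ \theta(f_1)v-vf_0).
\end{aligned}
\end{equation}

For $i\in J$ define an $\sE$-module $L_i$ by
\[
(L_i^0,L_i^1):=\begin{cases}(K_i\oplus\dots\oplus K_{a-2},\ K_i\oplus\dots\oplus K_{a-1})&\text{if }i<a,\\ (K_i\oplus\dots\oplus K_{r-1},\ K_i\oplus\dots\oplus K_{r-1})&\text{if }i>a.\end{cases}
\]
Here $u$ is the inclusion, and $v$ sends $K_t$ identically to $\theta K_{t+1}$ for $t<r-1$ and kills $K_{r-1}$. Put $L_a=L_r=0$. For $j\in J$, the module $L_{j+1}$ is a submodule of $L_j$, and we set $U_j:=L_j/L_{j+1}$. We also define $U_a$, so that altogether
\[
U_j=(K_j,K_j,1,0)\ \text{ for }j\in J\setminus\{a-1\},\qquad U_{a-1}=(0,K_{a-1},0,0),\qquad U_a:=(P,P,0,1).
\]
Statements about $U_{a-1}$ are to be ignored when $a=1$.

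\begin{lemma}\label{E table}
Let $i,j\in J$.
\begin{enumerate}
\item If $i\neq j$, then $\RHom_\sE(L_i,U_j)=0$.
\item If $i>a$, then $\RHom_\sE(L_i,U_a)=0$. If $i<a$, then restriction gives an isomorphism $\RHom_\sE(L_i,U_a)\cong\RHom_\sE(U_{a-1},U_a)=\KK[-1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $K_j$ is not a summand of $L_i^1$. Then neither $K_j$ nor $K_{j-1}$ is a summand of $L^0_i$, so all terms of \eqref{E complex} vanish. Otherwise $j>i$, and so $K_{j-1}$ is a summand of $L_i^0$. If $j\neq a-1$, the map \eqref{E complex} is then $(f_0,f_1)\mapsto(f_1-f_0,\theta f_1)$, where $f_0,f_1\in\RHom_\sK(K_j,K_j)$. If $j=a-1$, it is $f_1\mapsto\theta f_1$. Both maps are isomorphisms.

(2) For $F=U_j$ with $j\neq a-1$ and $G=U_a$, the map \eqref{E complex} is $(f_0,f_1)\mapsto(f_1,-f_0)$, so $\RHom_\sE(U_j,U_a)=0$. For $j=a-1$, the only nonzero term is $\RHom_\sK(K_{a-1},P)=\KK[-1]$. The claim follows by filtering $L_i$.
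\end{proof}

Let $0\to U_a\to U'\to L_1\to0$ be the non-split extension given by \ref{E table}(2), with $U':=U_a$ if $a=1$. Set $U:=U'\oplus L_{a+1}$. This has a filtration
\[
U=U^1\supset U^2\supset\dots\supset U^r=0,\qquad U^j/U^{j+1}=U_j,
\]
where $U^j$ is the sum of $L_{a+1}$ and the preimage of $L_j$ in $U'$ for $j\leq a$, and $U^j=L_j$ for $j>a$. Dualising gives a flag of left $\sE$-modules
\[
V_B:=\big(D(U/U^2)\subset D(U/U^3)\subset\dots\subset D(U/U^r)=DU\big).
\]
We regard this as an $\sE$-$B$-bimodule, with $D(U/U^{j+1})$ at the vertex $j$. It is projective over $B$, since all arrows act injectively. Hence $\Phi:=\Hom_B(V_B,-)\colon\fmod B\to\fmod\sE$ is exact.

\begin{lemma}\label{Phi}
With notation as above,
\begin{enumerate}
\item $\Phi A_j=U_j$ for $1\leq j<r$, and $\Phi X_i=L_i$ for $i\in J$.
\item For $i\in J$ and $j\neq i$, the map $\RHom_B(X_i,A_j)\to\RHom_\sE(L_i,U_j)$ induced by $\Phi$ is an isomorphism.
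\item If $r\geq7$, then $V_B$ is faithful over $\sE$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A morphism $V_B\to[i,j]$ is the same as a functional on $D(U/U^{j+1})$ that vanishes on $D(U/U^i)$. So $\Phi[i,j]=U^i/U^{j+1}$, compatibly with inclusions and projections.

(2) By \eqref{B table} and \ref{E table}, both sides vanish unless $j=a>i$, and then both are $\KK[-1]$. The generator of the left side is the extension $[i,a]$. It is sent to $U^i/U^{a+1}$, which is non-split by \ref{E table}(2).

(3) If $r\geq7$, one of $L_1$ and $L_{a+1}$ is a subquotient $L$ of $U$ for which $L^1$ has at least three summands $K_t$. So for two values of $t$, the maps $u$ and $v$ send $K_t\subseteq L^0$ isomorphically onto different summands. Since $\sK$ acts faithfully on the sum of any two distinct $K_t$, it follows that $\sE$ acts faithfully on $L$.
\end{proof}

\subsection{Removing a String}
We now combine the above. The point is that the self-extensions of the $A_j$ disappear over $\Lambda_V$, and what replaces them moves strictly up the order \eqref{order}.

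\begin{prop}\label{key}
In the setting of \ref{setup}, let $\Lambda\to B$ be a string of type $(r,a)$ and degree $d$, and suppose that $\sE$ is a direct factor of $\sF$. Suppose further that, for some $h$ with $0\leq h<c\leq h+d$, there are isomorphisms
\begin{equation}\label{star}
\RHom_\Lambda(V,X)\cong\RHom_\Lambda(V_B,X)[-h]
\end{equation}
in $\mathrm D(\sF)$, natural for $X$ in the thick subcategory of $\Db(\fmod\Lambda)$ generated by the $A_j$ with $j\in J$. Then every $C$-module is $V$-exact, and for $i,j\in J$ with $i\not\equiv j-a$ we have
\[
\RHom_{\Lambda_V}(X_i,A_j)=\begin{cases}\KK&\text{if }i=j,\\0&\text{if }i\neq j.\end{cases}
\]
\end{prop}
\begin{proof}
Write $\iota^!:=\RHom_\Lambda(B,-)$ for the right adjoint of restriction along $\Lambda\to B$, and let $X$ be a $C$-module. Then $H^0(\iota^!X)=X$, which is exact in $X$. By induction on length, the definition of a string gives a triangle
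\[
X\to\iota^!X\to X^\sharp[-d]\to
\]
in which the first map is the unit, $X^\sharp$ is a $B$-module depending exactly on $X$, and $A_j^\sharp=A_{j-a}$. By \eqref{star} and adjunction, $\sY X\cong\Phi(\iota^!X)[-h]$. Since $h<c\leq h+d$, we get
\[
\tau^{<c}\sY X=\Phi X[-h],\qquad\tau^{\geq c}\sY X=\Phi X^\sharp[-h-d].
\]
Both $\Phi X$ and $\Phi X^\sharp$ are exact in $X$, so $X$ is $V$-exact.

Now apply \ref{les} to $X_i$ and $A_j$. A map $g\colon X_i\to A_j[t]$ corresponds under adjunction to the composite of the unit with $\iota^!g$. So the formula for $\partial$ shows that it factors as
\[
\Ext^t_\Lambda(X_i,A_j)=\Hom_{\mathrm D(B)}(X_i,\iota^!A_j[t])\to\Ext^{t-d}_B(X_i,A_{j-a})\xrightarrow{\ \Phi\ }\Ext^{t-d}_\sE(L_i,U_{j-a}).
\]
Since $i\not\equiv j-a$, the last map is an isomorphism by \ref{Phi}(2). The first map belongs to the long exact sequence of the triangle $A_j\to\iota^!A_j\to A_{j-a}[-d]\to$. Comparing this sequence with that of \ref{les} shows that $\Ext^t_{\Lambda_V}(X_i,A_j)$ and $\Ext^t_B(X_i,A_j)$ have the same dimension for all $t$. The result follows from \eqref{B table}.
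\end{proof}

\begin{thm}\label{one string}
Under the assumptions of \ref{key}, let $e'\in\Lambda$ be an idempotent that kills exactly the simple modules $A_j$ with $j\in J$, and set $e:=e'+1-\varepsilon$. Then
\begin{enumerate}
\item The algebra $e\Lambda_Ve$ has finite global dimension, and $\ns(e\Lambda_Ve)=\ns(\Lambda)-(r-2)+\ns(\sF)$.
\item Suppose also that $c=2$, that $\sF=\End_\Lambda(V)$, and that $\Lambda=\End_R(T)$ for a generator $T$. Write $e'\Lambda=\Hom_R(T,T')$, and let $T_1\to T_0$ be the map in $\operatorname{\mathsf{add}}T$ that induces $P_1\to P_0$. Then $e\Lambda_Ve\cong\End_R(T'\oplus\Ker(T_1\to T_0))$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By \ref{key} and \ref{les}, the $\Lambda$-module $C$ extends to a $\Lambda_V$-module killed by $1-\varepsilon$. So $C$ is a factor algebra of $\Lambda_V$, and $e$ kills exactly its simple modules. By \ref{tilting} and \ref{key}, the hypotheses of \ref{remove} hold for the order \eqref{order}. The count follows from \eqref{count}.

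(2) Here $e\Lambda_Ve=\End_\Lambda(e'\Lambda\oplus N)$ and $N=\Hom_R(T,\Ker(T_1\to T_0))$. The functor $\Hom_R(T,-)$ is fully faithful since $T$ is a generator.
\end{proof}

To arrange the condition $\sF=\End_\Lambda(V)$ we will use the following, which goes back to Brenner \cite{Brenner}.

\begin{lemma}\label{two operators}
There is a finite dimensional faithful left $\sE$-module $W$, with $DU$ as a direct summand, and there are $\phi_1,\phi_2\in\End_\sE(W)$ whose common centraliser in $\End_\KK(W)$ is $\sE$.
\end{lemma}
\begin{proof}
Since $W':=\sE\oplus DU$ is a generator, the centraliser of $\End_\sE(W')$ in $\End_\KK(W')$ is $\sE$. Let $f_1,\dots,f_t$ span $\End_\sE(W')$, and set $W:=(W')^{\oplus t+1}$. Let $\phi_1$ be the diagonal matrix with entries $1,\dots,t+1$. Let $\phi_2$ have the identity in positions $(i,i+1)$, have $f_i$ in position $(i+1,i)$, and be zero elsewhere. A linear map commuting with $\phi_1$ is block diagonal. If it also commutes with $\phi_2$, then its blocks are all equal and commute with every $f_i$.
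\end{proof}

\section{Rational Surface Singularities}

Let $R$ be a complete local rational surface singularity, whose dual graph has $\nu$ nodes and $\sigma$ chains. Contracting the chains in the minimal resolution $Y$ gives a normal surface $Z$, projective over $R$, with $\nu$ exceptional curves and $H^1(\cO_Z)=0$ \cite{Lipman}. It has $\sigma$ singular points $z$, and each is complete locally a cyclic quotient singularity $\frac1{r_z}(1,a_z)$ with $r_z$ and $a_z$ coprime \cite{Brieskorn}. Since the fibres of $Z\to\Spec R$ have dimension at most one, $H^1(Z,-)$ is right exact.

\subsection{A Resolution Containing Strings}
We first resolve $Z$ by a sheaf of algebras, and then take global sections, following the method of \cite{VdB}.

\begin{prop}\label{big}
There is a reflexive sheaf $\cT$ on $Z$, with $\cO_Z$ as a summand, such that $\Lambda:=\End_Z(\cT)$ has the following properties.
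\begin{enumerate}
\item $\Lambda$ has finite global dimension, and $\ns(\Lambda)=1+\nu+\sum_z(r_z-1)$.
\item For each singular point $z$ there is a string $\Lambda\to B_z$ of type $(r_z,a_z)$ and degree $1$. Its simple modules are killed by the idempotent of $\cO_Z$.
\item If $X$ is a $B_z$-module, then $\Ext^t_\Lambda(X,\Lambda)=0$ for $t\leq1$, and $\RHom_\Lambda(X,X')=0$ for every $B_{z'}$-module $X'$ with $z'\neq z$.
\end{enumerate}
\end{prop}
\begin{proof}
By \cite[\S3.2, \S3.5]{VdB} there is a globally generated vector bundle $\cT_0$ on $Z$, with $H^1(\cT_0^\vee)=0$, that generates $\mathrm D(\mathsf{Qcoh}\,Z)$. It has $1+\nu$ pairwise non-isomorphic indecomposable summands, one of which is $\cO_Z$.

Line bundles on $Y$ exist with arbitrary degrees on the exceptional curves, and the class group of $\widehat\cO_{Z,z}$ is the cokernel of the intersection matrix of the corresponding chain \cite{Lipman}. So for each $z$, and each nonzero class in that group, there is a rank one reflexive sheaf $\cN'$ with this class at $z$ which is locally free elsewhere. After an ample twist it is globally generated. Generators of the $R$-module $H^1(\cN'^\vee)$ define a locally split extension
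\[
0\to\cO_Z^{\oplus t}\to\cN\to\cN'\to0,
\]
in which $\cN$ is globally generated and $H^1(\cN^\vee)=0$. Let $\cT$ be the sum of $\cT_0$ and all these $\cN$, and set $\cA:=\mathcal End(\cT)$. Let $\mathcal I\subseteq\cA$ be the image of $\cT\otimes\cT^\vee$. It has finite colength and is a quotient of a sum of copies of $\cT^\vee$. Hence every sheaf between $\mathcal I$ and $\cA$ has vanishing $H^1$, and in particular $H^1(\cA)=0$.

Away from the singular points, $\cA$ is Morita equivalent to $\cO_Z$. Its completion at $z$ is Morita equivalent to the skew group algebra $\Pi$ of $\frac1{r}(1,a)$, where $(r,a)=(r_z,a_z)$ \cite{Auslander}. We present $\Pi$ by its McKay quiver, with vertices $\bZ/r$ and commuting arrows $x\colon j\to j+1$ and $y\colon j\to j+a$. The vertex $0$ corresponds to the free module, and each other vertex occurs exactly once in $\cT$.

(1) Let $F$ be a complex of $\cA$-modules, and let $F_\cO$ be its component at the summand $\cO_Z$. Its component at $\cT_0$ is then $F_\cO\otimes\cT_0^\vee$. So if the $\cT_0$-component of $\mathbf R\Gamma(F)$ vanishes, then $F_\cO=0$, and $F$ is supported at the singular points. If all of $\mathbf R\Gamma(F)$ vanishes, it follows that $F=0$. Thus $\cA$ is a compact generator without higher cohomology, and $\mathbf R\Gamma$ is an equivalence between the derived categories of $\cA$ and $\Lambda$.

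A finitely generated $\Lambda$-module corresponds to a complex $F$ that is bounded above, with coherent cohomology. Since $\Gamma$ has cohomological dimension at most one, $\mathbf R\Gamma(\mathcal H^tF)=0$ for $t\leq-2$, and so $F$ is bounded. As $\cA$ locally has finite global dimension, $F$ is perfect. Hence $\Lambda$ has finite global dimension.

The simple $\Lambda$-modules with nonzero $\cT_0$-component correspond to the $1+\nu$ simple modules of $\End_Z(\cT_0)$. By the above, the others are the simple $\cA$-modules $A_j$ at the points $z$, with $j\neq0$. This gives the count.

(2) Killing $y$ and the vertex $0$ gives a surjection $\cA\to B_z$, where $B_z$ is the path algebra of $1\to\dots\to r-1$. Its kernel contains $\mathcal I$, so $\Lambda\to B_z$ is surjective. Extensions between $B_z$-modules over $\Lambda$ can be computed over $\cA$, and hence over $\Pi$. The Koszul complex on $x^{r-i}$ and $y$ gives a resolution
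\[
0\to e_a\Pi\to e_0\Pi\oplus e_{i+a}\Pi\to e_i\Pi\to e_iB_z\to0.
\]
So for $j\neq0,a$, the complex $\RHom_\Lambda(e_iB_z,A_j)$ is $\KK$ if $i=j$, is $\KK[-1]$ if $i=j-a$, and is zero otherwise. This is the defining property of a string.

(3) Compute over $\cA$. The first statement holds since $\cA$ has depth two at $z$, and the second since the supports are disjoint.
\end{proof}

\subsection{The Main Result}
We now remove all long strings simultaneously.

\begin{thm}\label{main}
The singularity $R$ has a resolving order with at most $1+\nu+5\sigma\leq11\ell-16$ simple modules.
\end{thm}
\begin{proof}
Take $\Lambda$ as in \ref{big}, and let $\Sigma$ be the set of points $z$ with $r_z\geq7$. Set
\[
\sF:=\prod_{z\in\Sigma}\sE,\qquad V:=\bigoplus_{z\in\Sigma}V_{B_z},\qquad c:=1.
\]
The centre of $B_z$ is $\KK$, so $V\m=0$. By \ref{Phi}(3) and \ref{big}(3), we are in the setting of \ref{setup}. By \ref{big}(3) again, \eqref{star} holds with $h=0$ for each $z\in\Sigma$, using the factor of $\sF$ indexed by $z$. So \ref{key} applies to each of these strings.

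Write $J_z$ and $C_z$ for the set and the algebra attached to the string at $z$. As in the proof of \ref{one string}, each $C_z$ is a factor algebra of $\Lambda_V$. They have no simple modules in common, so their product is also a factor algebra. Let $X$ be a $C_z$-module and $X'$ a $C_{z'}$-module, with $z\neq z'$. Then $\RHom_\Lambda(X,X')=0$, and $\sY X$ and $\sY X'$ live over different factors of $\sF$. Hence $\RHom_{\Lambda_V}(X,X')=0$ by \ref{les}.

Thus \ref{remove} applies to $\prod_{z\in\Sigma}C_z$, for any total order that restricts to \eqref{order} on each $J_z$. It gives an algebra $\Lambda':=e\Lambda_Ve$ of finite global dimension, where $e=e'+1-\varepsilon$ and $e'\in\Lambda$ kills exactly the simple modules indexed by the $J_z$. We may choose $e'$ to contain the idempotent of $\cO_Z$. Each $z\in\Sigma$ contributes $(r_z-1)-(r_z-2)+4=5$ simple modules to $\Lambda'$, and each other $z$ contributes $r_z-1\leq5$. So $\ns(\Lambda')\leq1+\nu+5\sigma$.

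Since $\Ext^t_\Lambda(V,\Lambda)=0$ for $t\leq1$, maps from $N$ to a projective module extend uniquely to $P_0$. Write $e'\Lambda\oplus P_0=\Hom_Z(\cT,\cT')$ with $\cT'\in\operatorname{\mathsf{add}}\cT$, and let $M$ be the reflexive hull of $H^0(\cT')$. There are inclusions of $R$-algebras
\[
\Lambda'\subseteq\End_\Lambda(e'\Lambda\oplus N)\subseteq\End_Z(\cT')\subseteq\End_R(M),
\]
each of which is an equality away from $\m$. Hence $\Lambda'$ is a resolving order.

Finally, a tree with $\ell$ ends has $\nu\leq\ell-2$ nodes and $\sigma\leq\nu+\ell-1$ chains, which gives the second inequality.
\end{proof}

A cyclic quotient singularity has $(\nu,\sigma)=(0,1)$, and any other quotient singularity has $(\nu,\sigma)=(1,3)$ \cite{Brieskorn}. This completes the proof of \ref{main intro}.

\begin{prop}\label{lower}
If $\Lambda$ is a resolving order of $R$, then $\bZ\oplus\Cl(R)$ is generated by $\ns(\Lambda)$ elements. If the dual graph is a star whose $\ell\geq3$ arms each consist of a single $(-2)$-curve, then $\ns(\Lambda)\geq\ell$.
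\end{prop}
\begin{proof}
Since $\Lambda$ has finite global dimension, the Grothendieck group of $\fmod\Lambda$ is free of rank $\ns(\Lambda)$. It surjects onto $\bZ\oplus\Cl(R)$, by taking the rank and determinant of $(-)e_0$. For the star, $\Cl(R)$ is the cokernel of the intersection matrix \cite{Lipman}. This matrix has size $\ell+1$ and has rank $2$ modulo $2$, so $\Cl(R)\otimes\bZ/2$ has dimension $\ell-1$.
\end{proof}

Rational singularities with these dual graphs exist for every $\ell\geq 3$, by \cite[Theorems 1.1 and 1.5]{IW}.

\section{Veronese Subrings}

We follow the notation of \cite{IW}. Let $\bX$ be a weighted projective line with weights $(p,2,2,2,2,2)$ at points $\lambda_1,\dots,\lambda_6$, where $p\geq3$, and let $S$ be its coordinate ring. Let $\cE=\bigoplus_{0\leq\oy\leq\oc}\cO(\oy)$ be the canonical tilting bundle \cite{GL}. Fix
\[
\ox=b\ox_1+\ox_2+\dots+\ox_6+\beta\oc,\qquad 0<b<p,\quad(b,p)=1,\quad\beta\geq3,
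\]
and let $R$ be the completion of $S^{\ox}=\bigoplus_tS_{t\ox}$. This is a rational surface singularity \cite[Theorem 1.1]{IW}.

\subsection{A String in the Tilting Algebra}
Set
\[
\Gamma:=\prod_{t\geq0}\Gamma_t,\qquad\Gamma_t:=\Hom_\bX(\cE,\cE(t\ox)).
\]
By \cite[Theorem 1.9]{IW} we have $\Gamma\cong\End_R(T)$, where the CM generator $T$ is the completion of $\bigoplus_{0\leq\oy\leq\oc}S(\oy)^{\ox}$. The canonical algebra $\Gamma_0$ has $p+6$ simple modules, and these are also the simple $\Gamma$-modules. We identify $\Db(\fmod\Gamma_0)$ with $\Db(\coh\bX)$ using $\RHom_\bX(\cE,-)$.

By \cite[Theorem 1.3(1)]{IW}, the groups $\Ext^1_\bX(\cE,\cE(t\ox))$ vanish for $t\geq0$. So $-\otimes^{\mathbf L}_{\Gamma_0}\Gamma_t$ is the twist by $t\ox$, and there is a triangle of $\Gamma_0$-$\Gamma$-bimodules
\[
\Gamma_1\otimes^{\mathbf L}_{\Gamma_0}\Gamma\to\Gamma\to\Gamma_0\to.
\]
This shows that every $\Gamma_0$-module is perfect over $\Gamma$, so $\Gamma$ has finite global dimension. Applying $\RHom_\Gamma(-,X)$ shows that $\RHom_\Gamma(\Gamma_0,X)$ is the fibre of the multiplication map $X\to\RHom_{\Gamma_0}(\Gamma_1,X)$. For a $\Gamma_0$-module $X$, this map is zero. For $X=\Gamma$, it sends $\Gamma_t$ isomorphically onto $\RHom_{\Gamma_0}(\Gamma_1,\Gamma_{t+1})$, and misses only $\RHom_{\Gamma_0}(\Gamma_1,\Gamma_0)$. By adjunction, for all $\Gamma_0$-modules $F$ and $X$ we obtain
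\begin{align}
\RHom_\Gamma(F,X)&\cong\RHom_\bX(F,X)\oplus\RHom_\bX(F,X(-\ox))[-1],\label{Gamma 1}\\
\RHom_\Gamma(F,\Gamma)&\cong\RHom_\bX(F,\cE(-\ox))[-1].\label{Gamma 2}
\end{align}

For $j\in\bZ/p$ let $A_j$ be the simple sheaf $\cO(-j\ox_1)/\cO(-(j+1)\ox_1)$, so that $A_j(-\ox)=A_{j+b}$. For $0<j<p$ it is the simple $\Gamma_0$-module at the vertex $\cO((p-j)\ox_1)$. Killing all other vertices gives a surjection from $\Gamma$ onto the path algebra $B$ of $1\to\dots\to p-1$, with $e_iB=\cO(-i\ox_1)/\cO(-p\ox_1)$. For $j\neq0$, it follows that $\RHom_\bX(e_iB,A_j)$ is $\KK$ if $i=j$, and is zero otherwise. By \eqref{Gamma 1}, $\Gamma\to B$ is therefore a string of type $(p,p-b)$ and degree $1$.

\subsection{Twelve Summands}

\begin{thm}\label{Veronese}
There is a CM $R$-module $M=R\oplus M'$, with twelve indecomposable summands up to isomorphism, such that $\End_R(M)$ has finite global dimension.
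\end{thm}
\begin{proof}
We construct the bimodule $V$ from a vector bundle on $\bX$. Take $W,\phi_1,\phi_2$ as in \ref{two operators}, and set $\mathbb W:=W\oplus W$. Let $H_2,\dots,H_6\subset\mathbb W$ be the two summands, the diagonal, and the graphs of $\phi_1$ and $\phi_2$. The linear endomorphisms of $\mathbb W$ that preserve these five subspaces are exactly the elements of $\sE$. Write $\mathbb W=W_0\oplus DU$ as $\sE$-modules, and set $W_j:=W_0\oplus D(U/U^{j+1})$ for $0\leq j<p$.

Let $\cV\subseteq\mathbb W\otimes\cO(-\oc)$ be the subsheaf which is everything away from the $\lambda_i$, and which is given by
\[
\sum_{j=0}^{p-1}W_j\otimes x_1^j\cO(-\oc)\ \text{ near }\lambda_1,\qquad H_i\otimes\cO(-\oc)+\mathbb W\otimes x_i\cO(-\oc)\ \text{ near }\lambda_i\ \ (i\geq2).
\]
An endomorphism of $\cV$ is a matrix of rational functions on $\mathbb P^1$. The exponents of $x_i$ above are smaller than the weight of $\lambda_i$, so this matrix has no poles, and hence it is constant. A constant matrix preserves $\cV$ exactly when it preserves all the $W_j$ and $H_i$. Thus $\End_\bX(\cV)=\sE$.

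Since $\Hom_\bX(\cE,\cO(-\oc))=0$, the object $\cV[1]$ is a $\Gamma_0$-module, namely $V:=\Ext^1_\bX(\cE,\cV)$. It satisfies $\End_\Gamma(V)=\sE$ and $V\m=0$.

The bundle $\cV$ contains $\mathbb W\otimes\cO(-\oz)$ as a subsheaf of full rank, where $\oz:=\oc+(p-1)\ox_1+\ox_2+\dots+\ox_6$. For $\oy\leq\oc$ we have
\[
\oy-\ox+\oz\leq(2-\beta)\oc+(p-1-b)\ox_1\not\geq0,
\]
since $\beta\geq3$. Hence $\Hom_\bX(\cV,\cE(-\ox))=0$. By \eqref{Gamma 2} it follows that $\Ext^t_\Gamma(V,\Gamma)=0$ for $t\leq2$. So we are in the setting of \ref{setup}, with $\sF=\sE$ and $c=2$.

To check \eqref{star}, let $\cV'\subseteq\cV$ agree with $\cV$ away from $\lambda_1$, and be $W_0\otimes\cO(-\oc)+\mathbb W\otimes x_1^p\cO(-\oc)$ near $\lambda_1$. The quotient $\cV/\cV'$ is $\bigoplus_{j=1}^{p-1}(W_j/W_0)x_1^j$, which is the bimodule $V_B$. Setting $V':=\Ext^1_\bX(\cE,\cV')$, we obtain an exact sequence of $\sE$-$\Gamma$-bimodules
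\[
0\to V_B\to V'\to V\to0.
\]
Near $\lambda_1$ the bundle $\cV'$ is a sum of copies of $\cO$, so $\RHom_\bX(\cV',A_j)=0$ for $j\neq0$. If $j\in J$, then both $j$ and $j+b$ are nonzero modulo $p$, so $\RHom_\Gamma(V',A_j)=0$ by \eqref{Gamma 1}. Hence \eqref{star} holds with $h=1$.

Now \ref{one string} gives a module $M=T'\oplus\Ker(T_1\to T_0)$ whose endomorphism ring has finite global dimension. The module $M$ is reflexive, hence CM, and $R$ is a summand of $T'$. Up to isomorphism, $M$ has $(p+6)-(p-2)+4=12$ indecomposable summands.
\end{proof}

\section{Gorenstein Threefolds}

\subsection{The Construction}
Let $q\geq5$, let $G=\frac1{2q+1}(1,q,q)$, and let $R=\KK[[x,y,z]]^G$. This is an isolated Gorenstein singularity. The skew group algebra $\Pi=\End_R(\KK[[x,y,z]])$ is CM and has global dimension three. Its quiver has vertices $\bZ/(2q+1)$, with commuting arrows $x\colon j\to j+1$ and $y,z\colon j\to j+q$. The vertex $0$ corresponds to $R$.

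\begin{thm}\label{threefold}
There is a CM $R$-module $M=R\oplus M'$, with $q+9$ indecomposable summands up to isomorphism, such that $\End_R(M)$ has finite global dimension.
\end{thm}
\begin{proof}
Killing $y$, $z$ and all vertices outside $\{1,\dots,q-3\}$ gives a surjection $\Pi\to B$, where $B$ is the path algebra of $1\to\dots\to q-3$. Set $J=\{1,\dots,q-4\}$. The Koszul complex on $x^{q-2-i},y,z$ resolves $e_iB$. Its terms in homological degrees $0,1,2,3$ are the projectives at the vertices
\[
i;\qquad q-2,\ i+q;\qquad i-1,\ 2q-2;\qquad q-3 .
\]
Of these, only $i$ and $i-1$ can lie in $J$. Hence $\Pi\to B$ is a string of type $(q-2,q-3)$ and degree $2$.

Take $W,\phi_1,\phi_2$ as in \ref{two operators}. Define a representation $V$ by placing $V_B$ on the vertices $1,\dots,q-3$, and a copy of $W$ at each of the vertices $q-2$, $q$, $2q-1$ and $2q$. Besides the arrows of $V_B$, the nonzero arrows are
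\[
\begin{array}{ll}
x=\text{inclusion}\colon\ q-3\to q-2,\qquad & (y,z)=(1,\phi_1)\colon\ 2q-1\to q-2,\\
x=1\colon\ 2q-1\to2q, & (y,z)=(1,\phi_2)\colon\ q\to2q .
\end{array}
\]
Every path of length two that involves $y$ or $z$ acts as zero, so the commutation relations hold. No cycle acts nontrivially, so $V\m=0$. An endomorphism of $V$ acts by the same map on all four copies of $W$, commutes with $\phi_1$ and $\phi_2$, and is determined by this map. So $\End_\Pi(V)=\sE$. Since $\Pi$ has depth three, we are in the setting of \ref{setup}, with $\sF=\sE$ and $c=2$.

The kernel of the surjection $V\to V_B$ is supported on the four new vertices. The Koszul resolution of the simple module at a vertex $w$ involves only the vertices $w$, $w\pm1$, $w+q$ and $w+q+1$. For $w\in\{q-2,q,2q-1,2q\}$, none of these lies in $J$. Hence \eqref{star} holds with $h=0$.

Now \ref{one string} gives a module $M=T'\oplus\Ker(T_1\to T_0)$ whose endomorphism ring has finite global dimension. Up to isomorphism, $M$ has $(2q+1)-(q-4)+4=q+9$ indecomposable summands, one of which is $R$. The cokernel of $T_1\to T_0$ is $Ve_0=0$, so the kernel is CM.
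\end{proof}

\subsection{Consequences for Minimality}
Suppose that a variety $X$ has canonical singularities and a finite cover $\pi\colon X'\to X$ with $X'$ smooth. Bondal and Orlov conjectured that the derived category of $\mathcal End(\pi_*\cO_{X'})$ embeds fully faithfully into every categorical desingularization of $X$ \cite[Conjecture 5.1]{BO}. Below, functors are $\KK$-linear and exact.

\begin{cor}\label{no embedding}
The following statements hold.
\begin{enumerate}
\item Let $\Lambda$ be the order in \ref{main}, or the algebra $\End_R(M)$ in \ref{Veronese}. If the minimal resolution $Y$ has more than $\ns(\Lambda)$ exceptional curves, then there is no fully faithful functor $\Db(\coh Y)\to\Db(\fmod\Lambda)$.
\item Let $q\geq10$ and $R^\circ:=\KK[x,y,z]^G$. There is a CM generator $M^\circ$ such that $\Lambda^\circ:=\End_{R^\circ}(M^\circ)$ has finite global dimension, and there is no fully faithful functor
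\[
\Db(\fmod\End_{R^\circ}(\KK[x,y,z]))\to\Db(\fmod\Lambda^\circ).
\]
\end{enumerate}
\end{cor}
\begin{proof}
A fully faithful functor preserves the Euler form $\chi$. It sends an object with endomorphism ring $\KK$ to a complex whose cohomology is killed by a maximal ideal of the base ring, and so has finite length.

(1) On finite length $\Lambda$-modules, $\chi$ has rank at most $\ns(\Lambda)$. On the structure sheaves of the exceptional curves, it is minus the intersection form, which is nondegenerate.

(2) The module $V$ in the proof of \ref{threefold} can be graded, with every arrow in degree one. So $M$ is the completion of a graded CM module $M^\circ$, which is locally free away from the origin. Hence $\Lambda^\circ$ has finite global dimension. Finite length $\Lambda^\circ$-modules supported away from the origin lie in the radical of $\chi$, so $\chi$ has rank at most $q+9$. On the simple modules of the skew group algebra at the origin, $\chi$ is a circulant matrix with eigenvalues $(1-\zeta)(1-\zeta^q)^2$, where $\zeta^{2q+1}=1$. Its rank is therefore $2q$, which exceeds $q+9$.
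\end{proof}

\end{document}
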